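# Stochastic Ordering of Ferromagnetic Phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ergodic Gibbs measures of an irreducible attractive spin system on $\mathbb Z^d$ are totally ordered by stochastic domination, in every dimension and at every positive temperature. Each of them is tail trivial and is determined by its magnetisation. Such a system therefore has no periodic, orientational or glassy order. Our conditions allow many-spin interactions, interactions of infinite range and quenched disorder, and they require no spin-flip symmetry. The results are illustrated on the random-cluster, Potts and random field Ising models.

## 1 Introduction

Consider a system of spins on $\mathbb Z^d$ in which raising one spin can only encourage the others to rise. Such an *attractive* system has a lowest and a highest Gibbs measure, and these two are well understood (Lebowitz and Martin-Löf, 1972). Our concern is with the phases that lie between them. For example, we might ask whether two coexisting phases can have the same magnetisation and yet differ in the position of a periodic pattern, in the choice of a preferred axis, or in a frozen arrangement of the kind expected in a spin glass. We call any such phenomenon *hidden order*.

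One might hope to dispose of the question by showing that there are no intermediate phases. This is false in general: three phases coexist in the Blume–Capel model (Bricmont and Slawny, 1989). We therefore need an argument that applies to an arbitrary phase, with no knowledge of the boundary conditions that produce it.

Let $\mu$ and $\nu$ be ergodic Gibbs measures, let $m(\cdot)$ denote magnetisation, and let $\preceq$ denote stochastic domination. Hidden order is excluded by the following two properties.

*Comparability:*
$$m(\mu)\le m(\nu)\quad\Longrightarrow\quad\mu\preceq\nu. \tag{1}$$

*Purity:*
$$\mu(A)\in\{0,1\}\quad\text{for every tail event }A. \tag{2}$$

We shall prove both. They are known for models whose phases have been listed by other means, such as the Ising model in zero field. To our knowledge they have remained open in general, even for the random-cluster model on $\mathbb Z^3$. Section 7 reviews the earlier approaches and their scope.

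## 2 Assumptions and notation

The set of sites is $V=\mathbb Z^d\times F$, where $F$ is a finite unit cell. Translations act on the first coordinate. Each site $i$ carries a spin $\sigma_i\in S=\{0,\dots,s\}$. We write $\Lambda_n=\{1,\dots,n\}^d\times F$.

The interactions may depend on an *environment* $\omega$, drawn from a standard probability space $(\Omega,\mathbb P)$ on which $\mathbb Z^d$ acts ergodically by measure-preserving maps $T_z$. A system without disorder is one for which $\Omega$ is a single point.

The system is described by a *specification*. For each finite $\Lambda\subset V$ and each $\tau\in S^V$, this gives a law $\gamma^\omega_\Lambda(\cdot\mid\tau)$ on $S^\Lambda$, measurable in $(\omega,\tau)$ and depending on $\tau$ only outside $\Lambda$. The laws are consistent: for $\Delta\subset\Lambda$, conditioning $\gamma^\omega_\Lambda$ on the spins in $\Lambda\setminus\Delta$ yields $\gamma^\omega_\Delta$. They are also covariant: $\gamma^{T_z\omega}$ is the translate of $\gamma^\omega$ by $z$.

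A *Gibbs measure* for $\gamma^\omega$ is a law on $S^V$ having these as its conditional laws. We introduce the symbol
$$\pi_\Lambda:=\gamma^\omega_\Lambda(\cdot\mid 0)$$
for the law with all exterior spins set to zero.

### 2.1 Structural conditions

We require the following for almost every $\omega$.

**Condition 1 (finite energy).** *For each site $i$, $e_i:=\inf_{a,\tau}\gamma^\omega_{\{i\}}(a\mid\tau)>0$.*

**Condition 2 (attraction).** *Each law $\rho=\gamma^\omega_\Lambda(\cdot\mid\tau)$ satisfies*
$$\rho(x\vee y)\,\rho(x\wedge y)\ge\rho(x)\,\rho(y). \tag{3}$$

Call distinct sites $i,j$ *linked* if there exist levels $a,b\in\{1,\dots,s\}$, a constant $c>0$, and a pattern of spins on a finite set not containing $i$ or $j$, such that $p=\gamma^\omega_{\{i,j\}}(\cdot\mid\tau)$ satisfies
$$p(a,b)\,p(a-1,b-1)\ge(1+c)\,p(a,b-1)\,p(a-1,b) \tag{4}$$
whenever $\tau$ displays that pattern.

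**Condition 3 (irreducibility).** *The links make $V$ a connected graph.*

Finally, boundary conditions must have a negligible effect on the free energy per site.

**Condition 4.** *There are measurable $b_n(\omega)\ge0$, with $\mathrm E\,b_n=o(n^d)$, such that $\gamma^\omega_{\Lambda_n}(x\mid\tau)\le e^{b_n}\pi_{\Lambda_n}(x)$ for all $x$ and $\tau$.*

We use two classical properties of a strictly positive law satisfying (3) (Fortuin, Kasteleyn and Ginibre, 1971; Karlin and Rinott, 1980).

- **(F1)** Increasing functions have non-negative covariance. This remains true after conditioning any spins to lie in given intervals.
- **(F2)** The conditional expectation of an increasing function, given some of the spins, is increasing in those spins.

Note that (3) and (4) are unaffected when the law is multiplied by positive single-site factors.

## 3 States and phases

**Definition 3.1.** A *state* is a measurable family $\mu=(\mu^\omega)$ such that, almost surely, $\mu^\omega$ is a Gibbs measure for $\gamma^\omega$ and $\mu^{T_z\omega}$ is its translate by $z$. A *phase* is a state for which the joint law of $(\omega,\sigma)$ is ergodic. Its *magnetisation* is
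$$m(\mu):=\mathrm E\sum_{i\in\Lambda_1}\sigma_i .$$

Without disorder, a phase is simply an ergodic translation-invariant Gibbs measure.

Every state is a mixture of phases, with weights that do not depend on $\omega$. To see this, decompose the joint law into ergodic components. Since $\mathbb P$ is ergodic, almost every component has $\omega$-marginal $\mathbb P$. The invariant $\sigma$-field is generated, up to null sets, by limits of spatial averages of bounded functions of $\omega$ and finitely many spins. These limits are unchanged when finitely many spins are altered. Conditioning on them therefore preserves the conditional laws $\gamma^\omega_\Lambda$ (compare Georgii, 2011, Chapter 14).

## 4 Ordering of the phases

Our plan is to couple two phases so that they rarely disagree in opposite directions at nearby sites. An entropy inequality achieves this for pairs of sites that interact strictly, whatever the other spins may be. We first show that a little noise gives *every* pair this property.

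### 4.1 Noisy threshold variables

For $u=(i,a)$, with $i\in V$ and $1\le a\le s$, let $\xi_u$ be the indicator of $\sigma_i\ge a$. Thus $\sigma_i=\sum_a\xi_{(i,a)}$. Fix $0<\varepsilon<1/2$, and obtain $X_u$ from $\xi_u$ by reversing it with probability $\varepsilon$, independently for each $u$. When $\sigma$ has law $\alpha$ on $S^\Lambda$, we write $\alpha^\varepsilon$ for the law of $X$. It is strictly positive.

For a strictly positive law of binary variables, a *log odds ratio* of the pair $u\ne v$ is a number
$$\log\frac{p_{11}p_{00}}{p_{10}p_{01}},$$
where $p_{ab}$ is the conditional probability of $(X_u,X_v)=(a,b)$ given some assignment of all the other variables.

**Lemma 4.1.** *Fix $\varepsilon$, and an environment satisfying Conditions 1–3. All log odds ratios of each $\pi_\Lambda^\varepsilon$ are non-negative. Moreover, for each $u\ne v$ there are $\kappa>0$ and a finite $D\subset V$ such that, for every finite $\Lambda\supseteq D$, all log odds ratios of $u,v$ under $\pi^\varepsilon_\Lambda$ are at least $\kappa$.*

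**Proof.** Given all the $X_w$ with $w\ne u,v$, the law of $\sigma$ has the form
$$\rho(\sigma)\propto\pi_\Lambda(\sigma)\prod_{i\in\Lambda}g_i(\sigma_i),\qquad \varepsilon^s\le g_i\le1. \tag{5}$$
This law satisfies (3), and
$$p_{11}p_{00}-p_{10}p_{01}=(1-2\varepsilon)^2\operatorname{Cov}_\rho(\xi_u,\xi_v).$$
The first assertion now follows from (F1). Since $p_{10}p_{01}\le1$, the second will follow from a positive lower bound on $\operatorname{Cov}_\rho(\xi_u,\xi_v)$ that holds for all laws (5), in all $\Lambda$ containing some fixed finite set.

Under (5), each value of $\sigma_i$ has conditional probability at least $t_i:=\varepsilon^se_i$, given the other spins. Hence any pattern on $D\subseteq\Lambda$ has conditional probability at least $\prod_{l\in D}t_l$, given the spins outside $D$. We distinguish three cases.

*Thresholds at one site.* If $u=(i,a)$ and $v=(i,b)$ with $a<b$, then
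$$\operatorname{Cov}_\rho(\xi_u,\xi_v)=\rho(\sigma_i\ge b)\,\rho(\sigma_i<a)\ge t_i^2 .$$

*Thresholds of a link.* Let $u=(i,a)$ and $v=(j,b)$ be as in (4), with the pattern supported on $D$. Condition on all spins other than $\sigma_i,\sigma_j$, and let $r$ be the conditional law of these two. By (F1) and (F2), the conditional means of $\xi_u$ and $\xi_v$ have non-negative covariance. So $\operatorname{Cov}_\rho(\xi_u,\xi_v)$ is at least the expectation of the conditional covariance, which equals
$$\sum_{x\ge a>x'}\ \sum_{y\ge b>y'}\{r(x,y)r(x',y')-r(x,y')r(x',y)\}.$$
Every term is non-negative by (3). When the pattern is present, the term with $(x,x',y,y')=(a,a-1,b,b-1)$ is at least $c(t_it_j)^2$. Hence
$$\operatorname{Cov}_\rho(\xi_u,\xi_v)\ge c(t_it_j)^2\prod_{l\in D}t_l .$$

*General thresholds.* For any third threshold $w$, the conditional covariance of $\xi_u,\xi_v$ given $\xi_w$ is non-negative by (F1). Because $\xi_w$ is binary, the conditional means are affine in it, and so
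$$\operatorname{Cov}_\rho(\xi_u,\xi_v)\ge
\frac{\operatorname{Cov}_\rho(\xi_u,\xi_w)\operatorname{Cov}_\rho(\xi_w,\xi_v)}{\operatorname{Var}_\rho(\xi_w)}
\ge\operatorname{Cov}_\rho(\xi_u,\xi_w)\operatorname{Cov}_\rho(\xi_w,\xi_v). \tag{6}$$
By Condition 3, $u$ and $v$ are joined by a finite path whose steps are of the first two kinds. Applying (6) along this path completes the proof. $\square$

### 4.2 Sequential coupling

Write $\mathrm H$ for entropy and $\mathrm D(\cdot\|\cdot)$ for relative entropy. The entropy step in the next lemma is familiar from transport proofs of the four functions theorem (Gozlan et al., 2021). We keep track of the remainder in the lattice inequality.

**Lemma 4.2.** *Let $\pi$ be a strictly positive law on $\{0,1\}^M$, under which all log odds ratios of $u,v$ are at least $\kappa_{uv}\ge0$. Any two laws $\alpha,\beta$ on $\{0,1\}^M$ have a coupling $(X,Y)$ such that*
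$$\sum_{u\ne v}\kappa_{uv}\,\mathrm P(X_u>Y_u,\ X_v<Y_v)\le \mathrm D(\alpha\|\pi)+\mathrm D(\beta\|\pi). \tag{7}$$

**Proof.** Generate the coordinates in order, using independent uniform variables $R_u$ on $[0,1]$. Let
$$p_u=\alpha(x_u=1\mid x_{<u}=X_{<u}),\qquad q_u=\beta(y_u=1\mid y_{<u}=Y_{<u}),$$
and set $X_u=1\{R_u\le p_u\}$ and $Y_u=1\{R_u\le q_u\}$. Then $X$ has law $\alpha$ and $Y$ has law $\beta$.

Let $h$ be the binary entropy function. The past of $X\vee Y$ is a function of $(X_{<u},Y_{<u})$, and further conditioning reduces entropy. The same holds for $X\wedge Y$. Thus
$$\mathrm H(X\vee Y)\ge\sum_u\mathrm E\,h(p_u\vee q_u),\qquad
\mathrm H(X\wedge Y)\ge\sum_u\mathrm E\,h(p_u\wedge q_u).$$
Adding these gives
$$\mathrm H(X\vee Y)+\mathrm H(X\wedge Y)\ge\sum_u\mathrm E\{h(p_u)+h(q_u)\}=\mathrm H(X)+\mathrm H(Y). \tag{8}$$

Next put $L=\log\pi$. The quantity
$$G(x,y):=L(x\vee y)+L(x\wedge y)-L(x)-L(y)$$
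is a double telescoping sum of log odds ratios, with one term for each pair $(u,v)$ such that $x_u>y_u$ and $x_v<y_v$. So $\mathrm E\,G(X,Y)$ is at least the left side of (7).

Finally, the relative entropy with respect to $\pi$ of the law of a random configuration $Z$ is $-\mathrm H(Z)-\mathrm E\,L(Z)$, and is non-negative. Applying this to $X\vee Y$ and $X\wedge Y$, and using (8), we obtain
$$0\le \mathrm D(\alpha\|\pi)+\mathrm D(\beta\|\pi)-\mathrm E\,G(X,Y).\qquad\square$$

For laws $\alpha,\beta$ on $S^\Lambda$, define
$$W(\alpha,\beta):=\min\ \mathrm E\sum_{i\in\Lambda}(\sigma_i-\sigma'_i)_+,$$
the minimum being over couplings of $\sigma\sim\alpha$ and $\sigma'\sim\beta$. This measures the failure of $\alpha\preceq\beta$.

**Lemma 4.3.** *Assume Conditions 1–4, and let $\mu,\nu$ be phases with $m(\mu)\le m(\nu)$. Draw $\omega$ from $\mathbb P$ and then $\tau$ from $\mu^\omega$. Write $\nu_n^\omega$ for the marginal of $\nu^\omega$ on $\Lambda_n$. Then*
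$$\mathrm E\,W\big(\gamma^\omega_{\Lambda_n}(\cdot\mid\tau),\,\nu^\omega_n\big)=o(n^d). \tag{9}$$

**Proof.** Fix $\varepsilon\in(0,1/2)$, $\eta>0$ and an integer $k\ge2$.

For an integer $r$, let $K_r(\omega)$ be the infimum of the log odds ratios of $\pi^\varepsilon_\Lambda$, taken over all pairs of thresholds at sites of $\Lambda_k$ and all finite $\Lambda$ containing the $r$-neighbourhood of $\Lambda_k$. This is a countable infimum, hence measurable. It is non-decreasing in $r$, and by Lemma 4.1 it is almost surely positive for large $r$. We may therefore fix $r$ and $\kappa>0$ with
$$\mathbb P(K_r<\kappa)\le\eta. \tag{10}$$

Given $(\omega,\tau)$, put $\alpha=\gamma^\omega_{\Lambda_n}(\cdot\mid\tau)$ and $\beta=\nu^\omega_n$. The law $\beta$ is a mixture of laws $\gamma^\omega_{\Lambda_n}(\cdot\mid\tau')$. By Condition 4, both $\alpha$ and $\beta$ are therefore bounded by $e^{b_n}\pi_{\Lambda_n}$. This bound survives the addition of noise, so $\alpha^\varepsilon$ and $\beta^\varepsilon$ each have relative entropy at most $b_n$ with respect to $\pi^\varepsilon_{\Lambda_n}$.

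Couple $X\sim\alpha^\varepsilon$ and $Y\sim\beta^\varepsilon$ by Lemma 4.2, taking for $\kappa_{uv}$ the least log odds ratio of $u,v$ under $\pi^\varepsilon_{\Lambda_n}$. Then draw the underlying spins $\sigma\sim\alpha$ and $\sigma'\sim\beta$ from their conditional laws given $X$ and given $Y$, respectively. Let $N$ be the total number of indicators reversed by the noise in the two copies. Then $\mathrm E N=2\varepsilon s|F|n^d$, and
$$\sum_{i\in\Lambda_n}(\sigma_i-\sigma'_i)_+\le\#\{u:X_u>Y_u\}+N. \tag{11}$$

A *block* is a set $\Lambda_k+z$, with $z\in k\mathbb Z^d$, whose $r$-neighbourhood lies in $\Lambda_n$. The blocks are disjoint, number at most $(n/k)^d$, and cover all but $o(n^d)$ sites. Call a block *mixed* if it contains thresholds $u,v$ with $X_u>Y_u$ and $X_v<Y_v$.

By covariance, all pairs in the block $\Lambda_k+z$ have $\kappa_{uv}\ge K_r(T_{-z}\omega)$. Since every $\kappa_{uv}$ is non-negative, (7) and (10) give
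$$\mathrm E(\text{number of mixed blocks})\le\frac{2\,\mathrm E\,b_n}{\kappa}+\eta\,(n/k)^d. \tag{12}$$
Each mixed block contributes at most $s|F|k^d$ to the count in (11).

In a block $B$ that is not mixed, all disagreements have the same sign. Its contribution is therefore exactly $(\sum_BX_u-\sum_BY_u)_+$. Since $m(\mu)\le m(\nu)$, this is at most
$$\Big|\sum_{i\in B}\sigma_i-k^dm(\mu)\Big|+\Big|\sum_{i\in B}\sigma'_i-k^dm(\nu)\Big|+N_B, \tag{13}$$
where $N_B$ counts the reversals in $B$.

After averaging over $(\omega,\tau)$, the spins $\sigma$ and $\sigma'$ have the stationary laws given by $\mu$ and $\nu$. The first two terms of (13) thus have total expectation $k^d\delta_k$, where $\delta_k$ depends only on $k$ and the two phases. By the mean ergodic theorem, $\delta_k\to0$.

Combining (11)–(13), and using $\mathrm E\,b_n=o(n^d)$, we find
$$\limsup_{n\to\infty}n^{-d}\,\mathrm E\,W(\alpha,\beta)\le s|F|(4\varepsilon+\eta)+\delta_k .$$
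As $\varepsilon$, $\eta$ and $k$ were arbitrary, (9) follows. $\square$

### 4.3 Main theorem

**Theorem 4.1.** *Assume Conditions 1–4, and let $\mu,\nu$ be phases with $m(\mu)\le m(\nu)$. Then, for almost every $\omega$, $\mu^\omega\preceq\nu^\omega$, and both measures are tail trivial.*

**Proof.** Let $f$ be the indicator of an increasing event depending on a finite set $A$ of sites. For finite $\Lambda\supseteq A$, define
$$\Delta(\Lambda):=\mathrm E\,\{\gamma^\omega_\Lambda(f\mid\tau)-\nu^\omega(f)\}_+,\qquad\tau\sim\mu^\omega .$$
Here $\gamma^\omega_\Lambda(f\mid\tau)$ is the conditional expectation of $f$ under $\mu^\omega$, given the spins outside $\Lambda$. By Jensen's inequality, $\Delta(\Lambda)$ is non-increasing in $\Lambda$.

Let $f_z$ be the translate of $f$ that depends on $A+z$. Monotonicity gives
$$f_z(\sigma)-f_z(\sigma')\le\sum_{i\in A+z}(\sigma_i-\sigma'_i)_+ .$$
Take expectations under a coupling that attains $W$ in (9), and sum over those $z$ with $A+z\subseteq\Lambda_n$. Each site is counted at most $|A|$ times. By covariance and Lemma 4.3,
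$$\sum_z\Delta(\Lambda_n-z)\le|A|\;\mathrm E\,W\big(\gamma^\omega_{\Lambda_n}(\cdot\mid\tau),\nu_n^\omega\big)=o(n^d).$$
The sum has $(1-o(1))n^d$ terms. Hence $\inf_\Lambda\Delta(\Lambda)=0$, and so $\Delta(\Lambda)\to0$ along any sequence $\Lambda\uparrow V$.

Let $\mathcal T$ be the tail $\sigma$-field of the spins. The backward martingale theorem now shows that, for almost every $\omega$,
$$\mu^\omega(f\mid\mathcal T)\le\nu^\omega(f)\qquad\mu^\omega\text{-almost surely}. \tag{14}$$
There are countably many choices of $f$, so (14) holds for all of them simultaneously. Integrating it gives $\mu^\omega\preceq\nu^\omega$.

Now take $\nu=\mu$. The two sides of (14) have the same mean, and so are equal almost surely. The functions $f$ span all functions of finitely many spins. Thus $\mathcal T$ is independent of every cylinder event, hence of itself. This proves tail triviality for every phase. $\square$

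**Corollary 1.** *For each real $m$ there is at most one phase $\mu_m$ with magnetisation $m$. Every state has the form*
$$\mu^\omega=\int\mu_m^\omega\,w(dm) \tag{15}$$
*for a non-random probability measure $w$.*

**Proof.** Two phases of equal magnetisation dominate each other, and so coincide. The representation then follows from §3. $\square$

**Corollary 2.** *In a system without disorder, every phase is isomorphic to a Bernoulli shift.*

**Proof.** Apply Lemma 4.3 with $\nu=\mu$. After averaging over $\tau$, the two configurations have the same expected total spin. So (9) gives $\mathrm E\sum_i|\sigma_i-\sigma'_i|=o(n^d)$. That is, the law in a large box, conditioned on its exterior, can be coupled to the unconditioned law with a vanishing expected fraction of disagreements. This property, Følner independence, implies that a stationary finite-valued field is Bernoulli (Adams, 1992). $\square$

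**Comment.** The constants of Lemma 4.1 may decay arbitrarily fast with distance, and as $\varepsilon\to0$. This does no harm, because $n$ tends to infinity first. It is the reason why no estimate on the decay of correlations is needed, and why critical points require no separate treatment.

## 5 Spatial symmetries

In this section there is no disorder. A Gibbs measure is *periodic* if it is invariant under a subgroup of $\mathbb Z^d$ of finite index.

**Definition 5.1.** A *spatial symmetry* is a permutation of $V$ that preserves the specification and normalises the group of translations.

The translations are spatial symmetries, and so are those lattice rotations and reflections that preserve the interactions.

**Theorem 5.1.** *Under Conditions 1–4, every periodic Gibbs measure is invariant under every spatial symmetry. In particular, it is translation invariant.*

**Proof.** The measure is invariant under $\ell\mathbb Z^d$ for some $\ell$. Regard $\ell\mathbb Z^d$ as the group of translations, with unit cell $\Lambda_\ell$. Conditions 1–4 continue to hold. By §3, it suffices to treat a Gibbs measure $\mu$ that is ergodic under $\ell\mathbb Z^d$.

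A spatial symmetry $g$ normalises $\ell\mathbb Z^d$, since every automorphism of $\mathbb Z^d$ preserves that subgroup. So $g\mu$ is again an ergodic Gibbs measure. The magnetisation of $\mu$ is the sum of the mean spins over the finitely many orbits of $\ell\mathbb Z^d$ on $V$, and $g$ merely permutes these orbits. Hence $m(g\mu)=m(\mu)$, and Corollary 1 gives $g\mu=\mu$. $\square$

## 6 Examples

We now check the conditions in several familiar models.

**Example 1.** Let the weight of a configuration be $\exp\sum_A\Phi_A(\sigma_A)$. Suppose the interaction is translation invariant, each $\Phi_A$ is supermodular, and $\sum_{A\ni i}\|\Phi_A\|_\infty<\infty$. Conditions 1 and 2 are immediate. Condition 4 holds with
$$b_n=4\sum\|\Phi_A\|_\infty=o(n^d),$$
the sum being over sets $A$ that meet both $\Lambda_n$ and its complement. Sites $i,j$ are linked as soon as one $\Phi_A$ has one strictly positive mixed difference in $\sigma_i$ and $\sigma_j$.

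Whenever these links connect $V$, all our conclusions apply. This covers ferromagnetic Ising models with summable couplings in arbitrary periodic fields, the Blume–Capel model, and attractive many-spin interactions. $\square$

**Example 2.** In the random-cluster model on $\mathbb Z^d$, with $d\ge2$, $0<p<1$ and $q>1$, the sites are the edges of the lattice. The specification is
$$\gamma_\Lambda(x\mid\tau)\propto p^{|x|}(1-p)^{|\Lambda|-|x|}q^{k(x,\tau)},$$
where $k$ counts the open clusters meeting endpoints of $\Lambda$ (Grimmett, 2006, §4.4).

The conditional probability that an edge is open is either $p$ or $p/\{p+q(1-p)\}$, which gives Condition 1. Condition 2 is the supermodularity of $k$. Changing $\tau$ changes $k$ by $O(n^{d-1})$ when $\Lambda=\Lambda_n$, which gives Condition 4.

For Condition 3, take two edges of a unit square. Open its other two edges, and close all remaining edges at its corners. The odds ratio of the chosen pair is then $q>1$. These links connect all the edges.

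We conclude that, for all these $d$, $p$ and $q$, the ergodic random-cluster measures form a chain. Each is tail trivial, is Bernoulli, is determined by its edge density, and is invariant under all automorphisms of the lattice. $\square$

**Example 3.** The ferromagnetic Potts model in zero field is covered indirectly. Take $d\ge2$ and a Potts Gibbs measure that is invariant and ergodic under $\ell\mathbb Z^d$. Open each edge joining equal colours independently with probability $p=1-e^{-\beta}$. The joint law of colours and edges is ergodic. Given the edges, the finite clusters have independent uniform colours (Biskup et al., 2000).

Let $\phi$ be the law of the edges. Conditioning on the colours outside a box shows that its marginal on $\Lambda_n$ is at most $e^{O(n^{d-1})}$ times the free random-cluster law. The average of the translates of $\phi$ therefore has zero specific entropy relative to the finite-volume random-cluster laws. By the variational principle of Seppäläinen (1998), a translation-invariant measure with this property is a random-cluster Gibbs measure. Hence so is its $\ell\mathbb Z^d$-ergodic component $\phi$.

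By Theorem 5.1, $\phi$ is invariant under all lattice automorphisms. Being translation invariant with finite energy, it has at most one infinite cluster (Burton and Keane, 1989), whose colour is constant by ergodicity. The Potts measure is thus obtained from $\phi$ by a colouring rule that commutes with the automorphisms.

We conclude that every periodic Gibbs measure of the Potts model is invariant under all automorphisms of $\mathbb Z^d$, at every temperature and for every number of colours. $\square$

**Example 4.** Consider the nearest-neighbour Ising ferromagnet in a stationary ergodic random field. Conditions 1–3 are immediate. Condition 4 holds with a deterministic $b_n=O(n^{d-1})$, so no moment assumption on the field is needed.

The barycentre of a translation-covariant metastate (Aizenman and Wehr, 1990) is a state, and so has the form (15). Its pure components therefore lie on a single chain, and each is a function of the field and of one real number.

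Draw two replicas $\sigma,\sigma'$ independently from such a state, in the same field, and condition on their labels $m,m'$ in (15). By tail triviality, covariances given $\omega$ tend to zero with distance. With the ergodic theorem, this gives
$$n^{-d}\sum_{i\in\Lambda_n}\sigma_i\sigma'_i\longrightarrow
\mathrm E\{\mu^\omega_m(\sigma_0)\,\mu^\omega_{m'}(\sigma_0)\}\qquad\text{in }L^2 .$$
The overlap is thus a deterministic function of the two magnetisations. In this sense the model has no spin-glass order, in any dimension, at any positive temperature and for any law of the field. $\square$

**Example 5.** Irreducibility cannot be omitted. On $\mathbb Z^2$, couple only diagonal neighbours, so that the even and odd sites form two independent Ising models. At low temperature, one may be in its upper phase and the other in its lower phase. The resulting Gibbs measure is periodic but not translation invariant. $\square$

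## 7 Related work

Lebowitz (1977) and Bricmont, Lebowitz and Pfister (1981) describe the invariant and periodic states of ferromagnets by means of correlation inequalities of Ginibre type. Their conclusions hold at temperatures where the free energy is differentiable. For the Ising model in zero field, Bodineau (2006) and Raoufi (2020) remove that restriction and show that there are at most two phases. This is a stronger conclusion than ours, obtained from the special structure of that model.

For the random-cluster model, uniqueness is known outside a countable set of values of $p$ (Grimmett, 2006). The phases of the random-cluster or Potts model have also been listed in two dimensions (Glazman and Manolescu, 2023) and for large $q$ (Martirosian, 1986). Examples 2 and 3 apply at all the remaining parameter values, including every point of first-order transition.

For the random field Ising model, Krzakala, Ricci-Tersenghi and Zdeborová (2010) use the positivity of covariances to bound the spin-glass susceptibility by the ferromagnetic one. Chatterjee (2015) proves concentration of the overlap in finite boxes with Gaussian fields. Example 4 concerns all covariant infinite-volume states and arbitrary ergodic fields, and it identifies the order among their pure components.

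The idea of ordering minimisers by comparing them with their maximum and minimum belongs to Aubry–Mather theory (Moser, 1986; Bangert, 1987). At positive temperature, Sheffield (2005) implements it for pair interactions by swapping clusters between independent samples. Lammers and Tassy (2024) use stochastic monotonicity in place of swapping to prove strict convexity of surface tension. Inequality (8) is also closely related to the concavity of the sequential variational objective of Liu and Yin (2026).

The sequential coupling alone excludes opposite disagreements only at sites that interact directly. It need not have finite energy, so distant disagreements cannot be brought together by a local modification. Lemma 4.1 is what overcomes this difficulty.

## 8 Discussion

We have shown that, under Conditions 1–4, magnetisation is a complete order parameter. The phases form a chain, each is pure, and in the absence of disorder none breaks a spatial symmetry. The conditions concern only the specification, and can be checked without any knowledge of the phase diagram.

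Two limitations should be stated. First, we do not determine the number of phases. In particular, the conjecture that the free and wired measures are the only ergodic random-cluster measures on $\mathbb Z^d$ remains open. Theorem 4.1 shows that any further ones would form a chain between these two, and would share their purity and all their symmetries. Second, our results do not classify Gibbs measures that contain interfaces, since these are not periodic.

Natural extensions would be to systems with hard constraints and to attractive point processes in the continuum. In the latter setting, the analogue of Theorem 5.1 would exclude crystallisation in every dimension.
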